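# The classification of simple graded Lie superalgebras of finite growth

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a complex graded-simple ℤ-graded Lie superalgebra of finite growth is finite-dimensional, a twisted loop superalgebra, a vectorial superalgebra from Kac's list, or a twisted superconformal algebra. This is the super analogue of Mathieu's theorem. We assume no Cartan matrix, Virasoro subalgebra, finite generation or uniform bound on multiplicities.

## 1. Introduction

We work over ℂ, and all subspaces respect parity. A Lie superalgebra $L=\bigoplus_{n\in\mathbb Z}L_n$ has *finite growth* if $\dim L_n$ is bounded by a polynomial in $|n|$. It is *graded-simple* if it is nonabelian and has no graded ideals except $0$ and $L$. It is *two-sided* if its degrees are unbounded both above and below.

Mathieu [M] classified the graded-simple Lie algebras of finite growth, proving a conjecture of Kac. For superalgebras, the following cases were known.

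- **Gradings bounded on one side.** These are covered by Kac's classifications of finite-dimensional and linearly compact simple Lie superalgebras [K1, K2]; see also [LS].
- **Algebras with a Cartan matrix.** These were classified by Kac, van de Leur [vdL], and Hoyt and Serganova [HS]. Sherman and Silberberg [SS] extended the construction to quasi-toral Cartan subalgebras and classified the finite-growth algebras of type Q. They met twisted superconformal algebras and three unidentified algebras.
- **Two-sided gradings under additional hypotheses.** See Cantarini [C].
- **Algebras containing the Virasoro algebra.** Building on [FK] and [B], Chen, Liu and Yang [CLY] proved the Kac–van de Leur conjecture [KL], in which the grading is defined by a Virasoro subalgebra. In that setting they also showed that polynomial growth forces bounded multiplicities.

The general problem is recorded as open in [BKLS]; see also [LS]. We solve it here.

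Let $\zeta$ be a primitive $m$-th root of unity. If $\mathfrak s$ is a finite-dimensional simple Lie superalgebra and $\sigma$ is an automorphism with $\sigma^m=1$, the *twisted loop algebra* is $\bigoplus_n\{s:\sigma s=\zeta^ns\}\otimes t^n$.

Next let $S$ be one of the simple superalgebras of formal vector fields in one even variable $t$:
$$W(1|\ell),\qquad S'(1|\ell)\ (\ell\ge2),\qquad K(1|\ell),\qquad E(1|6).\tag{1}$$
Let $D$ be an even continuous surjective derivation of $S$. Let $\sigma$ be a continuous automorphism commuting with $D$, with $\sigma^m=1$. Put
$$\widetilde L(S,D,\sigma)=\bigoplus_{n\in\mathbb Z}\{s\in S: Ds=ns,\ \sigma s=\zeta^ns\}.$$
For $D=\partial_t$ and $m=1$, these are the vector fields with coefficients Laurent polynomial in $e^t$. The pairs $(S,D)$ are classified in [FK]. They correspond to the finite simple conformal superalgebras of types $W$, $S$, $\widetilde S$, $K$ and $CK_6$.

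**Theorem.** *Every graded-simple Lie superalgebra $L$ of finite growth is one of the following.*

- **(a)** *A finite-dimensional simple Lie superalgebra.*
- **(b)** *A twisted loop algebra of a finite-dimensional simple Lie superalgebra.*
- **(c)** *A vectorial superalgebra: the grading is bounded on one side, and $\prod_nL_n$ is one of Kac's infinite-dimensional simple linearly compact Lie superalgebras.*
- **(d)** *A twisted superconformal algebra: $L$ is the unique minimal ideal of some $\widetilde L(S,D,\sigma)$, and has finite codimension in it.*

In particular, a two-sided graded-simple Lie superalgebra of finite growth has uniformly bounded components. The theorem also applies to all graded-simple subquotients of the finite-growth algebras $\mathfrak g(\mathcal A)$ of [SS], with no integrability or regularity condition on the Cartan datum. So that construction produces no new graded-simple superalgebra of finite growth.

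The main task is to find a proper subalgebra of finite codimension. Sections 4–8 do this for finitely generated two-sided algebras. Section 9 identifies these algebras, and Section 10 removes finite generation. The use of a Cartan subalgebra of $L_0$, and the separate treatment of algebras without weights, follow [M]. Section 4 uses Weisfeiler's filtration, and Section 5 is an elementary relative of Gabber's involutivity theorem.

## 2. Preliminaries

### Quoted results

**(Q1)** A finite-dimensional Lie superalgebra with solvable even part is solvable [K1, Prop. 1.3.3].

**(Q2)** Let $S$ be a simple linearly compact Lie superalgebra, possibly finite-dimensional. The maximal tori $\mathfrak t$ of $\operatorname{Der}S$ are conjugate [CK, Thm. 1.7]. Call $\dim(\mathfrak t\cap S)$ the rank of $S$. The following facts are read off the lists in [K1, K2]; see [FK, §2.2] and [CK, Prop. 1.8].

1. $S$ contains an $\mathfrak{sl}_2$-triple of even $\mathfrak t$-weight vectors.
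2. $S$ has a $\mathfrak t$-stable Lie filtration $S=S_{(-a)}\supset S_{(-a+1)}\supset\cdots$ defining its topology, with $[S_{(1)},S_{(1)}]$ open. The number $\dim S/S_{(a+1)}$ is bounded in terms of the rank. If $S$ is finite-dimensional, $\dim S$ itself is so bounded.
3. If $S$ is infinite-dimensional and $\dim S/S_{(k)}=O(k)$, then $S$ is in the list (1). For a suitable filtration of such an $S$, every even continuous derivation is a multiple of $\partial_t$ plus a derivation preserving the filtration, and $\partial_t$ has finite-dimensional kernel on $\operatorname{gr}S$.

**(Q3)** Suppose an infinite-dimensional linearly compact Lie superalgebra has a maximal open subalgebra containing no nonzero ideal. Then it has an open ideal $S\otimes\Lambda(n)$, with $S$ simple linearly compact [CK, Thm. 1.5, Prop. 1.8].

**(Q4)** A two-sided graded-simple Lie *algebra* of finite growth is a twisted loop algebra or the Witt algebra [M].

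**(Q5)** A linear difference system over $\mathbb C(n)$ has a Picard–Vessiot ring inside the ring of germs of sequences. Its Galois group is a linear algebraic group. The fractions fixed by the identity component are rational in $n$ on each residue class modulo some $q$ [PS, Ch. 1 and Prop. 4.1].

### Roots

Write $V_{[a,b]}=\bigoplus_{a\le n\le b}V_n$. Modules may have infinite-dimensional components unless we say otherwise. Let $L$ be graded-simple with finite-dimensional components, and let $L^*$ be its graded dual. For any linear form $\chi$ on $L$, put $B_\chi(x,y)=\chi([x,y])$. If $\chi\neq0$ is even, the radical of $B_\chi$ is a proper subalgebra.

Fix a Cartan subalgebra $\mathfrak h$ of the even part of $L_0$. Decompose $L=\bigoplus L^\alpha$ by generalized eigenvalue and degree, where $\alpha=(\bar\alpha,\deg\alpha)\in\mathfrak h^*\times\mathbb Z$. The $\alpha$ that occur are *roots*, and $\bar\alpha$ is the *weight* of $\alpha$. We write $\alpha(h)$ for $\bar\alpha(h)$. Root vectors are always taken homogeneous for parity.

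Let $Q$ be the group generated by the roots, and let $E\subset\mathfrak h^*$ be the span of the weights. We extend elements of $E$ to $L$ by zero on the odd part and on the other root spaces. If $V$ is graded by roots, $V^\times$ is the sum of its components of nonzero weight.

A *pair* with root $\alpha$ consists of $x\in L^\alpha$ and $y\in L^{-\alpha}$ of equal parity. Its *coroot* is $[x,y]\in\mathfrak h$. A root is *real* if it has a coroot not killed by $E$. It is *good* if it has an even pair with $\alpha([x,y])=2$. Let $R$ be the set of real roots and $\bar R$ the set of their weights.

We use four elementary facts.

**(F1)** If $h\in\mathfrak h$ is not killed by $E$ and $A=\bigoplus_{\alpha(h)\ne0}L^\alpha$, then $A+[A,A]$ is an ideal, hence equals $L$.

**(F2)** For given $i,j$, there is a finite-dimensional $U'\subset U(L)_{j-i}$ with $U'z=L_j$ for every nonzero homogeneous $z\in L_i$. Indeed, take $U'$ with the same image in $\operatorname{Hom}(L_i,L_j)$ as $U(L)_{j-i}$.

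**(F3)** We have $B_{z\chi}(x,y)=\pm B_\chi([z,x],y)\pm B_\chi(x,[z,y])$. Hence the $\chi\in L^*$ with $B_\chi$ of finite rank form a graded submodule. So do the $\chi$ for which $B_\chi$ involves only finitely many weights. Each of these submodules is $0$ or $L^*$.

**(F4)** If $v_1,\dots,v_r$ generate $L$, then $L=\sum[v_i,L]$. If a ℤ-graded Lie superalgebra $\mathfrak g$ is generated by $\mathfrak g_{[-c,c]}$, then $\mathfrak g_{>0}$ is generated by $\mathfrak g_{[1,c]}$, and similarly for $\mathfrak g_{<0}$.

**Lemma 2.1.** *A graded-simple module that is not simple has an automorphism of positive degree. If $L$ or $L^*$ is not simple, then $L$ is of type (b).*

*Proof.* In a proper nonzero submodule, consider the nonzero elements $v_i+\dots+v_{i+w}$ with $w$ minimal. Then $w>0$. Their lowest components span a nonzero graded submodule, hence the whole module. By minimality, $v_i\mapsto v_{i+w}$ is a well-defined automorphism.

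For the second claim, take an automorphism $\theta$ of the module $L$ of least positive degree $m$. Then $\mathfrak s=L/(\theta-1)L$ is finite-dimensional and $\mathbb Z/m$-graded, and $L$ is its twisted loop algebra. A proper nonzero ideal of $\mathfrak s$ would give $w<m$ above. ∎

### Brackets of opposite degrees

**Lemma 2.2.** *Let $\mathfrak g$ be a ℤ-graded Lie superalgebra generated by $\mathfrak g_{[-c,c]}$, with components of any dimension. Let $\pi:X\otimes Y\to Z$ be a nonzero morphism of graded modules. Assume that:*

- *$X$ and $Y$ are generated by finitely many components, and have no nonzero graded quotient with finitely many nonzero components;*
- *no nonzero vector of $Z$ is killed by $\mathfrak g_{>0}$ or by $\mathfrak g_{<0}$.*

*Then for every $n$ in some half-line of ℤ, there are $i,j$ within $2c$ of $n$ with $\pi(X_i,Y_{-j})\ne0$.*

*Proof.* Let $P(i,j)$ be the statement $\pi(X_i,Y_{-j})=0$. For large $i,j$ we have $X_i=\sum_{k=1}^c\mathfrak g_kX_{i-k}$ and $Y_{-j}=\sum_{k=1}^c\mathfrak g_{-k}Y_{-j+k}$. By equivariance, $P(i,j)$ then follows from any one of the following conditions, assumed for all $1\le k\le c$:

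1. $P(i-k,j)$ and $P(i-k,j-k)$;
2. $P(i-k,j)$ and $P(i,j+k)$;
3. $P(i,j-k)$ and $P(i-k,j-k)$;
4. $P(i,j-k)$ and $P(i+k,j)$.

Rules 2 and 4 use the hypothesis on $Z$.

Suppose $P$ holds on $[n,m]^2$, with $n$ large and $m\ge n+2c$. Rule 1 gives $P(m+1,j)$ for $n+c\le j\le m$. Rule 2 extends this down to $j=n$. Rules 3 and 4 then give $P(i,m+1)$ for $n\le i\le m+1$. By induction, $\pi(X_{\ge n},Y_{\le-n})=0$.

So if the conclusion fails on both half-lines, then for some $n$,
$$\pi(X_{\ge n},Y_{\le-n})=\pi(X_{\le-n},Y_{\ge n})=0.$$
Let $X^+,X^-$ be the submodules generated by $X_{\ge n},X_{\le-n}$, and define $Y^\pm$ likewise. The orthogonal of $Y_{\le-n}$ is $\mathfrak g_{<0}$-stable, so it contains $X^+$. Hence $\pi(X^+,Y^-)=0$, and similarly $\pi(X^-,Y^+)=0$.

By hypothesis, $X=X^++X^-$ and $Y=Y^++Y^-$. So $\pi(X^+,Y^+)$ is a quotient of $X/X^-\otimes Y/Y^-$. It is bounded below, hence zero. Likewise $\pi(X^-,Y^-)=0$. Thus $\pi=0$, a contradiction. ∎

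**Lemma 2.3.** *Let $L$ be two-sided and generated by $L_{[-c,c]}$. There is a constant $c_1=c_1(L,c)$ with the following property. Let $X=LX$ and $Y=LY$ be finitely generated graded modules, and let $\pi:X\otimes Y\to L$ be a nonzero morphism. Then for all $n$ in a half-line,*
$$L_{[-c,c]}\subset\sum_{|i-n|,\,|j-n|\le c_1}\pi(X_i,Y_{-j}).$$
*Consequently, for each nonzero homogeneous $\chi\in L^*$, the rank of $B_\chi$ on $L_{[-n,n]}$ grows at least linearly in $n$. If $E\neq0$, the degrees of the real roots have bounded gaps.*

*Proof.* A graded $L$-module with finitely many nonzero components has nonzero annihilator, so it is trivial. A nonzero vector of $L$ killed by $L_{>0}$ or $L_{<0}$ would generate an ideal bounded on one side. So Lemma 2.2 applies, and (F2) gives the inclusion. For the consequences, take $X=Y=L$ and enlarge $c$ if necessary. ∎

## 3. Algebras with few real roots

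From now on $L$ is graded-simple of finite growth.

**Proposition 3.1.** $E\ne0$.

*Proof.* Suppose $E=0$. By Engel's theorem, $L_0$ acts nilpotently on each $L_n$. Simplicity then forces $L_{<0}\neq0$. A graded-simple module that is bounded above is determined by its top component. So it is trivial if the degree-zero subalgebra acts nilpotently there.

*First, $L$ is not finitely generated.* Let $v$ be the generator of $U(L)/U(L)L_{\ge0}$, and put $M=U(L)Lv\neq0$. Since $L$ is perfect, $LM=M$. If $L$ were finitely generated, then $M$ would be too, and would have a graded-simple quotient. That quotient would be trivial, contradicting $LM=M$.

Now fix a homogeneous $s\ne0$, and let $L'$ be the subalgebra generated by $L_{[-c,c]}$. For large $c$, the ideal $I$ of $L'$ generated by $s$ satisfies $s\in[I,I]$, so $I$ is perfect. The space $P=L'+L_{>0}$ is a subalgebra, and $V=L/P$ is an $L'$-module bounded above.

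*We claim that $IV=0$.* All graded-simple subquotients of $V$ are trivial. So any product of $\dim V_n$ degree-zero elements of $L'U(L')$ kills $V_n$. Consider a word in homogeneous elements whose partial degrees are at most $k$ in absolute value. It follows that this word kills $V_n$ once its length exceeds $\sum_{|i|\le k}\dim V_{n+i}$.

In $U(L')$ there is a homogeneous identity $s=\sum u_1su_2su_3$. Iterating it $j$ times writes $s$ as a sum of words of length at least $2^j$, with partial degrees $O(j)$. Finite growth gives $sV=0$, which proves the claim.

Put $P_{(0)}=P$ and $P_{(j+1)}=\{z\in P_{(j)}:[z,L]\subset P_{(j)}\}$. Then $[P_{(i)},P_{(j)}]\subset P_{(i+j)}$ and $I\subset P_{(1)}$. So the graded ideal $\bigcap P_{(j)}$ contains $I$, and $P=L$. Symmetrically, $L'+L_{<0}=L$. Hence $L=L'$ is finitely generated, a contradiction. ∎

**Proposition 3.2.** *If $R$ is finite, then $L$ is of type (a) or (c), and has a good root. Moreover, $|R|$ is bounded in terms of $\dim E$.*

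*Proof.* By (F3), $B_\chi$ has finite rank for all $\chi\in L^*$. So the bracket extends continuously to $S=\prod L_n$. A loop algebra has infinitely many real roots, so $L^*$ is simple by Lemma 2.1. Hence $S$ is simple.

By (Q2), $S$ is topologically finitely generated, with generators that can be taken in $L$. Their homogeneous components generate $L$. By Lemma 2.3, $L$ is not two-sided.

Choose $\mathfrak t$ containing the degree derivation and the semisimple parts of $\operatorname{ad}\mathfrak h$. Then $\mathfrak t\cap S\subset\mathfrak h$ embeds in $E^*$, so the rank of $S$ is at most $\dim E$. The triple in (Q2) gives a good root. Since $\mathfrak h\cap S_{(1)}$ acts nilpotently on each $L_n$, the space $E$ kills $S_{(1)}$. Therefore $|R|\le\dim S/S_{(a+1)}$. ∎

## 4. Real roots of nonzero weight

**In Sections 4–9, $L$ is two-sided and generated by $L_{[-c,c]}$.** Fix $d$ with $\dim L_n\le|n|^d$ for large $|n|$. The group $Q$ is free of finite rank, and $\|\bar\alpha\|=O(|\deg\alpha|)$ on roots. Call $L$ *sublinear* if $\|\bar\alpha\|=o(|\deg\alpha|)$ on roots. We reverse the grading whenever convenient. Sections 4–8 prove the following.

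**Theorem 4.1.** *The numbers $\dim L_n$ are bounded, and $L$ has a proper subalgebra of finite codimension.*

**Proposition 4.2.** *For each nonzero $\lambda\in E$, infinitely many roots of nonzero weight have a coroot $h$ with $\lambda(h)\ne0$.*

*Proof.* Suppose not. Then the radical of $B_\lambda$ contains a subspace of finite codimension in $L^\times$. Enlarge the radical to a maximal proper $Q$-graded subalgebra $P$, and put $V=L/P$. Thus $\dim V^\times<\infty$. All submodules below are $Q$-graded.

*Every nonzero $P$-submodule of $V$ has a nonzero weight.* Otherwise some root vector $z\notin P$ of weight zero satisfies $[z,P^\times]\subset P^\times$. The normalizer of $P^\times+[P^\times,P^\times]$ then strictly contains $P$, so it is $L$. This contradicts simplicity, because $P^\times\ne0$ by (F1).

It follows that $V$ has a minimal nonzero submodule $G$. Put $W=G^\times\neq0$. By minimality, $G=W+P^\times W$, and $P^\times$ kills no nonzero vector of weight zero in $G$. As in (F2), there is a finite set $\mathcal U$ of monomials in root vectors of $P$ with the following property: for each nonzero homogeneous $w\in W$, those $uw$ with $u\in\mathcal U$ that lie in $W$ span $W$.

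*We claim that $G$ is finite-dimensional.* Fix $J$ large compared with the degrees occurring in $W$ and $\mathcal U$. Take root vectors $a,b\in P^\times$ and $v\in G$ whose degrees are within $J$ of $n,-n,n$ respectively, with $|n|$ large.

Then $v$ has weight zero and $av=0$, so $abv=[a,b]v$. The element $[a,b]$ lies in the finite-dimensional space $P_{[-2J,2J]}$. It kills $G_k$ unless $k$ is within a bounded distance of $0$ or $\pm n$. If some $abv$ were nonzero for infinitely many $n$, we would obtain infinitely many linearly independent elements $[a,b]$. So all these products $abv$ vanish for large $|n|$.

Suppose $0\ne v\in G_n$ for such an $n$, and choose $b$ with $w=bv\ne0$. For $u\in\mathcal U$ with $uw\in W$, moving $b$ to the left gives $uw=\sum b'v'$, with $b',v'$ of the kind just considered. Hence every $a$ as above kills $W$. This gives $G_n=0$, a contradiction. The claim follows.

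Let $F_0=P$, let $F_1$ be the preimage of $G$, and put $F_{j+1}=F_j+[F_1,F_j]$. Then $\bigcup F_j=L$. With $G^j=F_j/F_{j-1}$, the bracket gives surjections of $P$-modules $G\otimes G^j\to G^{j+1}$. For large $j$, both $G^j$ and $G^{j+1}$ have weight zero. So the surjection kills $W\otimes G^j$, and it is zero because $W$ generates $G$.

Thus $P$ has finite codimension. A nonzero homogeneous $\chi$ vanishing on $P$ then has $B_\chi$ of finite rank, contrary to Lemma 2.3. ∎

## 5. From a bounded module to a subalgebra of finite codimension

**Proposition 5.1.** *Suppose $L$ is not sublinear. Suppose it has a finitely generated graded module $X$ with $\dim X_k\le b$ for all $k\ge0$, and with $X_k\ne0$ for infinitely many $k\ge0$. Then $L$ has a proper subalgebra of finite codimension.*

*Proof.* **Weights.** For large $k$ we have $X_k=\sum_{i=1}^cL_iX_{k-i}$. So the weights of $X_k$ are $O(k)$.

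By (F2), there is $C$ such that, for large $k$, no nonzero homogeneous element of $L_{[-c,c]}$ kills $X_{[k-C,k+C]}$. Otherwise $L_{[1,c]}$ would kill $X_{[k-c,k]}$, forcing $X_{>k}=0$.

A root vector $z$ of large degree $\pm n$ can be carried to a nonzero element of $L_{[-c,c]}$ by generators of the opposite sign. So $z$ does not kill $X_{[2n-C,4n+C]}$. Its weight is therefore a difference of two weights of $X_{[0,6n]}$. Since $L$ is not sublinear, there are $h\in\mathfrak h$ and $k_\nu\to\infty$ such that the eigenvalues of $h/k_\nu$ on $X_{k_\nu}$ converge, not all to zero.

**Traces.** We claim that $\operatorname{tr}(u|X_k)=O(k^m)$ for each degree-zero product $u$ of $m$ root vectors. We may assume that $u$ is even with total root $0$. Let $f(\beta)$ be its trace on the generalized weight space $X^\beta\subset X_k$. We use induction on $m$, which lets us reorder the factors of $u$.

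- If a factor has root $\gamma\ne0$, cyclicity of the trace gives $f(\beta)=\pm f(\beta-\gamma)+O(k^{m-1})$. Iterate in a direction in which the degree does not increase. After $O(k)$ steps we reach a bounded degree or a zero space.
- If all factors have root $0$ and one is odd, cyclicity gives $f(\beta)=-f(\beta)+O(k^{m-1})$.
- If $u\in U(\mathfrak h)$, triangularize the action.

This proves the claim.

**Symbols.** Consider sequences $a_\nu=\sum_Ic_{I,\nu}k_\nu^{-|I|}z^I$. Here $z^I$ runs over finitely many PBW monomials, $|I|$ is the length, and the coefficients are bounded. Fix a nonprincipal ultrafilter, and define the symbol of $a$ to be $\sum_I(\lim c_{I,\nu})z^I\in\operatorname{Sym}(L)$. Symbols multiply, and the symbol of $k_\nu[a_\nu,a'_\nu]$ is the Poisson bracket of the symbols.

Let $J_n$ be the graded ideal of symbols of sequences such that $a_\nu$ kills $X_{[k_\nu-n,k_\nu+n]}$. Then
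$$\{\operatorname{Sym}(L)_{[-j,j]},J_n\}\subset J_{n-j},\qquad \dim(\operatorname{Sym}(L)/J_n)_j\le(2n+1)b^2.\tag{2}$$
For the inequality, take more than $(2n+1)b^2$ elements of degree $j$ and lift them to sequences. For each large $\nu$, a combination with unit coefficient vector kills the window. Its limit is a nontrivial relation modulo $J_n$.

By the trace bound, $\lim\operatorname{tr}(a_\nu|X_{k_\nu})$ depends only on the symbol when $a$ has degree zero. It vanishes on $J_0$, and it is nonzero on infinitely many powers of $h$. So $h$ is not nilpotent modulo $J_0$. The Nullstellensatz holds for ℂ-algebras of countable dimension. It gives a homomorphism $\chi:\operatorname{Sym}(L)\to\mathbb C$ with $\chi(J_0)=0$ and $\chi(h)\ne0$.

**Rank.** Suppose the form $\chi(\{\cdot,\cdot\})$ has rank at least $r$ on $\operatorname{Sym}(L)_{[-n,n]}$. Choose parity-homogeneous $a_i,a_i'$ in that space, for $1\le i\le r$, with $\chi(\{a'_i,a_j\})=\delta_{ij}$ and $\chi(a_j)=0$. Applying three brackets and then $\chi$ shows that the products $a_ia_ja_l$ with $i<j<l$ are independent modulo $J_{3n}$. By (2),
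$$\binom r3\le(6n+1)^2b^2.\tag{3}$$
So $B_\chi$ has rank $O(n^{2/3})$ on $L_{[-n,n]}$.

Suppose the degrees in which $\chi|_L$ is nonzero were bounded on one side. Its extreme homogeneous component is a limit of rescalings of $\chi$ by grading automorphisms, so it would satisfy the same rank bound. This contradicts Lemma 2.3.

Hence there are even homogeneous $x,y\in L$ with $\deg x>0>\deg y$ and $\chi(x)\chi(y)\ne0$. Put $n=\deg x-\deg y$. Every homogeneous $z\in L$ can be multiplied into $\operatorname{Sym}(L)_{[-n,n]}$ by a power of $x$ or of $y$. So the differentials at $\chi$ of the elements of that space span $L$. By (3), $B_\chi$ has finite rank on all of $L$. Its radical is the required subalgebra. ∎

**Lemma 5.2.** *If $L$ has a proper subalgebra of finite codimension, then $L$ is of type (b), or $L$ is simple and embeds densely in a simple linearly compact superalgebra. In both cases $L$ maps with dense image to a simple linearly compact superalgebra.*

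*Proof.* By Lemma 2.1 we may assume $L$ is simple. Take a maximal subalgebra $P$ of finite codimension, and complete $L$ for the filtration $P_{(j)}$ defined in Section 3. By (Q3), the completion has an open ideal $S\otimes\Lambda(n)$. This ideal contains $L$, since $L$ is simple and infinite-dimensional. Now project to $S$. ∎

## 6. An expansion lemma

We use an ultrapower over ℕ, denoted by a star, and put $\mathbb K={}^*\mathbb C$. Dimensions of internal spaces are nonstandard integers. All constants are standard. By transfer of (F2), Lemma 2.3 holds for $L_{\mathbb K}=L\otimes\mathbb K$.

For $\alpha\in{}^*Q$, put
$$M_\alpha=\bigoplus_{\gamma\in Q}{}^*L^{\alpha+\gamma}.$$
Then $M_0=L_{\mathbb K}$, and $[L,M_\alpha]=M_\alpha$ by (F4).

If $\deg\alpha$ is infinite, let $\mathcal L=\mathcal L(\alpha)$ be the subalgebra generated by $M_0$ and $M_{\pm\alpha}$, using ordinary finite sums and brackets. It is graded by *level*: $\mathcal L=\bigoplus_{r\in\mathbb Z}\mathcal L_r$, with $\mathcal L_r\subset M_{r\alpha}$. We grade the $L$-module $\mathcal L_r$ by the *offset* $\deg-r\deg\alpha$.

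Call a level $r>0$ *active* if $[[L,\mathcal L_r],[L,\mathcal L_{-r}]]\ne0$. At an active level, Lemma 2.3 applies to the modules $U(L_{\mathbb K})Lx$ and $U(L_{\mathbb K})Ly$, for suitable root vectors $x\in\mathcal L_r$ and $y\in\mathcal L_{-r}$. Call $\alpha$ *rich* if the active levels have bounded gaps in ℕ.

**Lemma 6.1.** *If root vectors $x\in\mathcal L_r$ and $y\in\mathcal L_{-r}$ have nonzero weights and $[x,y]\ne0$, then $r$ is active.*

*Proof.* We may assume $x$ and $y$ are iterated brackets of root vectors from $M_{\pm\alpha}$. Take the internal span of all brackets with the same sequence of roots as $x$. Some $h\in\mathfrak h$ acts invertibly on it. Choose $h'$ similarly for $y$. By transfer, there are two such brackets $x',y'$ with $[[h,x'],[h',y']]\ne0$. ∎

An operator is *negligible* on $W$ if its rank on $W$, divided by $\dim W$, is infinitesimal.

**Lemma 6.2.** *Let $\alpha$ be rich, of degree $N>0$, and let $s\ge3$. There is $\epsilon>0$ such that, for each large standard integer $T$, there is a finite set $\Sigma\subset{}^*E$ with the following properties.*

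1. *Every affine line contains at most $2s$ points of $\Sigma$.*
2. *Let $W\neq0$ be an internal sum of root spaces of one degree, with weights outside $\Sigma$. Suppose every element of $M_{-\alpha}$ is negligible on $W$. Then*
$$\dim\sum_Ix_IW\ge\epsilon\,T^{s-2}\dim W$$
*for finitely many operators $x_I$, each a product of $s$ root vectors with real roots. The $x_I$ have a common degree, which lies in $[TN,3sTN]$.*

*Proof.* **Choice of pairs.** Consider the levels $r$ with $T\le r<T(1+1/s)$. If two sums of at most $s$ such levels are equal, they have the same number of terms.

A positive proportion of these levels are active. At least half of the half-lines given by Lemma 2.3 point in the same direction, so they have a common point $j$. At each corresponding level $r$, choose finitely many pairs in $\mathcal L_r\times\mathcal L_{-r}$ whose coroots separate ${}^*E$. We can take their roots to be real and of the form $r\alpha+\gamma$, with $\gamma\in Q$ and $|\deg\gamma-j|\le c_1$.

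Fix $q$ such that $qQ$ contains no nonzero root of degree zero. Colour each pair by its parity, by $\deg\gamma$, and by $\gamma\bmod qQ$. The number of colours is bounded independently of $T$.

**Gram matrices.** Let $I$ and $J$ each be a set of $s$ pairs with distinct levels. Assume all these pairs have one colour, and that $I$ and $J$ have the same total level. Let $x_I$ be the product of the first members of $I$, and $y_J$ the product of the second members of $J$.

By PBW, modulo $U(\mathcal L)\mathcal L_{<0}$, the product $y_Jx_I$ is a sum $g_{JI}$ of products of level-zero Lie monomials in disjoint sets of these $2s$ letters. Each such monomial has equally many $x$'s and $y$'s. So it is even, and its root has degree zero and lies in $qQ$. Hence it belongs to $\mathfrak h_{\mathbb K}$, and $g_{JI}\in U(\mathfrak h_{\mathbb K})$.

Each product has at most $s$ factors, with equality only when every factor is the bracket of two letters of opposite levels. A weight $\mu\in{}^*E$ is a character of $U(\mathfrak h_{\mathbb K})$. So for each colour and total level we obtain a matrix $(\mu(g_{JI}))$ of polynomials in $\mu$, of degree at most $s$. There are $O(T)$ such matrices.

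**The set $\Sigma$.** Let $0\ne\lambda\in{}^*E$. At each chosen level, select one pair whose coroot $h_r$ has $\lambda(h_r)\ne0$. Keep the most frequent colour, and then the most frequent total level of $s$-element subsets. This gives $p=\lceil\epsilon_1T^{s-1}\rceil$ subsets, with $\epsilon_1>0$ independent of $T$ and $\lambda$. For these subsets,
$$\mu(g_{JI})=\pm\delta_{IJ}\prod_{r\in I}\mu(h_r)+\text{terms of degree less than }s.$$
The corresponding minor has degree $sp$, and its leading form does not vanish at $\lambda$.

Let $\Sigma$ be the Zariski-closed set where all our matrices have rank less than $p/2$. The minor above vanishes to order greater than $p/2$ at each point of $\Sigma$. So a line with direction $\lambda$ contains at most $2s$ points of $\Sigma$. Since $\lambda$ is arbitrary, $\Sigma$ has no point at infinity, and is therefore finite.

**Conclusion.** For one of the $O(T)$ matrices, the weights where its rank is at least $p/2$ account for a fraction at least $\epsilon_2/T$ of $\dim W$. Triangularizing $\mathfrak h$ shows that the operator matrix $(g_{JI})$, acting on a sum of copies of $W$, has rank at least $(p/2)(\epsilon_2/T)\dim W$.

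This operator differs negligibly from $(y_Jx_I)$, because $M_{-\alpha}$ generates $\mathcal L_{<0}$. Finally, $(y_Jx_I)$ factors through $\sum x_IW$. ∎

## 7. Theorem 4.1 when $\bar R$ is finite or $L$ is sublinear

Let $\Lambda$ be a group generated by roots with linearly independent weights. In both cases $R\cap\Lambda$ is finite. If $L$ is sublinear, every coset of $\Lambda$ contains only finitely many roots. A subalgebra generated by root spaces with roots in $\Lambda$ is then finite-dimensional. Its simple quotients have rank at most $\dim\mathfrak h$, since the zero root space contains a maximal torus. By (Q2), these quotients have bounded dimension.

**Step 1. There are infinitely many good roots.** By Proposition 4.2, we can choose real roots $\alpha_i$ with coroots $h_i$ such that $\alpha_i(h_{i+1})\ne0$ and $|\deg\alpha_{i+1}|>i|\deg\alpha_i|$. Draw an arrow $i\to j$ if $\alpha_i(h_j)\ne0$, allowing loops.

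Every tail of the sequence contains an oriented cycle. Indeed, take finitely many of its coroots spanning all of them; each of these indices has an arrow to one of them. Choose a shortest cycle in the tail. Its matrix $(\alpha_i(h_j))$ is monomial, hence invertible.

The spaces $L^{\pm\alpha_i}$ on this cycle generate a perfect subalgebra $\mathfrak a$, whose roots are separated by the $h_i$. Let $\mathfrak s$ be a graded-simple quotient of $\mathfrak a$. The image of $\mathfrak a\cap\mathfrak h$ is a Cartan subalgebra for $\mathfrak s$, and $\mathfrak s$ has finitely many real roots. By Proposition 3.2 it has a good root $\gamma=\sum a_i\alpha_i$, which is also good for $L$.

The integers $a_i$ are bounded independently of the tail. If $\bar R$ is finite, they are determined by elements of $\bar R$. In the sublinear case, $\sum|a_i|\le\dim\mathfrak s$. Since the degrees of the $\alpha_i$ grow rapidly, $|\deg\gamma|\to\infty$ as the tail recedes.

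**Step 2. Strings along a good root $\gamma$ are finite.** A string is a run of roots $\beta+k\gamma$ with consecutive $k$. The claim is clear if $L$ is sublinear, so assume $\bar R$ is finite.

We first find rich elements. Take a large finite set of good roots $\gamma_i$ with the same weight. The even parts of the $L^{\pm\gamma_i}$ generate a perfect Lie algebra. All the $\gamma_i$ remain good in a graded-simple quotient $\mathfrak s$, because each of their coroots acts invertibly on all the generators.

The weights of $\mathfrak s$ span a line. So if the set is large enough, Proposition 3.2 shows that $\mathfrak s$ has infinitely many real roots, and hence is two-sided. It is not the Witt algebra, in which distinct roots have distinct weights. By (Q4), $\mathfrak s$ is a loop algebra, stable under multiplication by some $t^{\pm m}$.

Let $(x_1,y_1)$ be the good pair for $\gamma_1$, and let $N$ be an infinite multiple of $m$. Apply lifts of $t^{N}[x_1,y_1]$ and $t^{-N}[x_1,y_1]$, $r$ times each, to $x_1$ and $y_1$ respectively. The results have nonzero bracket. By Lemma 6.1, $\alpha=(0,N)$ is rich.

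Now let $h$ be the coroot of a good pair for $\gamma$. Suppose some $\gamma$-string is infinite, say with degrees tending to $+\infty$. The function
$$F(\beta)=\dim L^\beta\cdot|\beta(h)|^{d+1}(\deg\beta)^{-2d-2}$$
tends to zero as $\deg\beta\to+\infty$. Take $\beta_1$ of infinite degree $N_1$ on the string. Let $\beta$ maximize $F$ among the roots of degree at least $N_1$. Then
$$|\beta(h)|^{d+1}\ge F(\beta)(\deg\beta)^{d+2}\ge|\beta_1(h)|^{d+1}N_1^{-d},$$
so $\beta(h)$ is infinite. Choose a rich $\alpha=(0,N)$ with $N-\deg\beta$ finite. Then $M_{-\alpha}$ kills $M_\beta$, since no root of finite degree has infinite weight.

For each standard $k\ge1$ there is a constant $C_k$ with
$$\dim{}^*L^\beta\le C_k\left(\dim{}^*L^{\beta+k\gamma}+\dim{}^*L^{\beta-k\gamma}\right).\tag{4}$$
Otherwise some nonzero vectors of ${}^*L^\beta$ are killed by both $(L^{\gamma}_{\bar0})^k$ and $(L^{-\gamma}_{\bar0})^k$. These vectors form an $\mathfrak h$-stable space. By PBW, used in both orders, the module they generate under $L^{\pm\gamma}_{\bar0}$ has only the roots $\beta+i\gamma$ with $|i|<k$. The commutator $h$ has trace zero on it, so $|\beta(h)|\le2k$. This is false.

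Apply Lemma 6.2 with $s=2d+5$. For some $k\le2s+1$, both weights $\bar\beta\pm k\bar\gamma$ lie outside $\Sigma$. Let $W$ be the larger of the two root spaces on the right of (4). The operators $x_I$ have at most $|\bar R|^s$ different roots. So there is a root $\beta'$ with
$$\dim{}^*L^{\beta'}\ge\epsilon'T^{2d+3}\dim{}^*L^\beta,\qquad N_1\le\deg\beta'\le4sT\deg\beta,$$
and with $\beta'(h)-\beta(h)$ finite. Here $\epsilon'>0$ is independent of $T$. For large $T$ we get $F(\beta')>F(\beta)$, a contradiction.

**Step 3. Triples and reflections.** For good $\gamma$, the spaces $L_{\bar0}^{\pm\gamma}$ now generate a finite-dimensional perfect Lie algebra acting locally finitely on $L$. Its zero root space is nilpotent. So in a graded Levi factor the zero component is a Cartan subalgebra, and the simple root vectors lie in $L^\gamma$.

We may therefore fix an $\mathfrak{sl}_2$-triple $(e,h,f)$ with $e\in L^\gamma$ and $f\in L^{-\gamma}$. The associated automorphism $r_\gamma$ maps $L^\beta$ onto $L^{\beta-\beta(h)\gamma}$. We claim:

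$(*)$ *The numbers $\beta(h)$ are bounded, as $\beta$ runs over the roots having a coroot $k$ with $\gamma(k)\ne0$.*

This is clear if $\bar R$ is finite. Assume $L$ is sublinear and $\beta(h)\ne0$.

If $\bar\beta$ and $\bar\gamma$ are independent, then $L^{\pm\beta}$ and $L^{\pm\gamma}$ generate a finite-dimensional perfect algebra. In a simple quotient $h$ survives. Hence so do $e$, then $k$, and then a vector of root $\beta$. The quotient has bounded dimension, so $\beta(h)$ is bounded.

If $\bar\beta=a\bar\gamma$, then $\beta(k)\neq0$, and $L^{\pm\beta}$ generate a finite-dimensional perfect algebra. By (Q1), some multiple $j\beta$ is good. The value of $\gamma$ on the middle element of its triple is the integer $2/(ja)$. So $|a|\le2$. This proves $(*)$.

**Step 4. Two triples with the same finite spectrum.** There are distinct good roots $\gamma,\gamma'$ with the same weight. This is clear if $\bar R$ is finite.

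Suppose $L$ is sublinear, and let $\gamma,\gamma'$ be any good roots, with middle elements $h,h'$. If $\gamma(h')=0$, then $\gamma'(h)=0$; otherwise the two reflections produce infinitely many roots in $\gamma'+\mathbb Z\gamma$. Together with $(*)$, this shows that the good roots take only finitely many values on each middle element. Finitely many middle elements span all of them. So two distinct good roots satisfy $\gamma'(h)=\gamma(h')=2$. The reflections then produce all $\gamma+k(\gamma'-\gamma)$, and sublinearity gives $\bar\gamma=\bar\gamma'$.

In either case, put $\delta=\gamma'-\gamma$ and $w=r_\gamma r_{\gamma'}$. Then $\bar\delta=0$, $\deg\delta\ne0$, and
$$w\beta=\beta-\beta(h')\delta+\beta(h'-h)\gamma.$$
Suppose $E$ does not kill $h'-h$. By (F1), some root $\beta$ with $\beta(h'-h)\ne0$ has a coroot $k$ with $\gamma(k)\ne0$. Then $\gamma(w^nk)=\gamma(k)$, while $(w^n\beta)(h)$ is unbounded. This contradicts $(*)$. Since $h$ and $h'$ act semisimply, we conclude that $h=h'$.

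Every $\gamma+k\delta$ is conjugate to $\gamma$ or $\gamma'$, so it carries a triple with middle element $h$. Hence if $\beta$ is a root with $\beta(h)>0$, then $\beta-\gamma-k\delta$ is a root for every $k\in\mathbb Z$. The eigenvalue $\beta(h)-2$ therefore occurs in the finite-dimensional space $L_{[0,|\deg\delta|]}$. So $\operatorname{ad}h$ has finite spectrum.

**Step 5. Conclusion.** Write $L=\bigoplus_jL(j)$ for the eigenspace decomposition of $h$. For $j>0$, both $(\operatorname{ad}e)^j$ and $(\operatorname{ad}e')^j$ map $L(-j)$ bijectively onto $L(j)$, and they have different degrees. So $\dim L(\pm j)_n$ is periodic in $n$. By (F1) and (F4), $\dim L(0)_n$ is bounded too.

Put $\varepsilon=\operatorname{ad}(e+e')$. For $j>0$, the lowest and highest homogeneous components of $\varepsilon^j:L(-j)\to L(j)$ are bijective. Hence:

- $\varepsilon^j$ is injective with finite-dimensional cokernel, and its image contains no nonzero homogeneous element;
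- $\varepsilon^j$ becomes bijective in the algebra $\widehat L$ of formal series with degrees bounded below.

By the second property, there is an operator $\varphi$ on $\widehat L$ such that $(\varepsilon,\operatorname{ad}h,\varphi)$ is an $\mathfrak{sl}_2$-triple. The bracket is a weight-zero vector killed by $\varepsilon$ in the $\mathfrak{sl}_2$-module $\operatorname{Hom}(\widehat L\otimes\widehat L,\widehat L)$. This module has finitely many weights, so $\varphi$ also kills the bracket. Thus $\varphi$ is a derivation, and
$$P=\{z\in L:\varphi^iz\in L\text{ for all }i\}$$
is a subalgebra. It is the largest $\mathfrak{sl}_2$-submodule contained in $L$. It is proper, because $P(2)=\varepsilon^2P(-2)$ does not contain $e$.

For $j\ge0$, the subalgebra $P$ contains $\Pi_j=L(-j)\cap\ker\varepsilon^{j+1}$. The map
$$\varepsilon^{j+1}:L(-j)\to L(j+2)/\varepsilon^{j+2}L(-j-2)$$
has finite-dimensional target, and its kernel is $\Pi_j+\varepsilon L(-j-2)$. By descending induction on $j$, the space $P(-j)$ has finite codimension in $L(-j)$. Then so does $P(j)=\varepsilon^jP(-j)$ in $L(j)$. Hence $P$ has finite codimension. ∎

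## 8. Theorem 4.1 in the remaining case

Now $\bar R$ is infinite and $L$ is not sublinear. Call $\beta\in{}^*R$ *remote* if its weight is nonstandard. Then $\deg\beta$ is infinite, and all weights of $M_{r\beta}$ are nonzero for $r\ne0$.

For remote $\beta$, let $Z$ be the quotient of the $\mathcal L(\beta)$-module $\bigoplus_rM_{r\beta}$ by its largest root-graded submodule that vanishes in level $0$. Let $\mathbb L$ be the image of $\mathcal L(\beta)$ in $Z$. It is a Lie superalgebra with $\mathbb L_0=L_{\mathbb K}=[\mathbb L_1,\mathbb L_{-1}]$, and it has no proper nonzero root-graded ideal. By PBW, a nonzero root vector of level $\pm k$ in $Z$ is not killed by $(\mathcal L_{\mp1})^k$.

**Step 1. The levels of $\mathbb L$ are unbounded in both directions.** Suppose not. After replacing $\beta$ by $-\beta$ if necessary, there is $a\ge1$ with $\mathbb L_{\pm a}\ne0$ and $\mathbb L_{<-a}=0$. Put $X=\mathbb L_{-a}$.

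The module $X$ has no $L$-invariants. Indeed, if $v\in X$ is an invariant root vector, then $\mathbb L_{-1}$ kills $[\mathbb L_1,v]$. That space generates an ideal in levels greater than $-a$, so it is zero. Then $v$ is central, so $v=0$.

Also $[X,\mathbb L_a]\ne0$. Otherwise $X$ would commute with $(\operatorname{ad}\mathbb L_{-1})^a\mathbb L_a=L_{\mathbb K}$. By Lemma 6.1, the level $a$ is active.

Lemma 2.3 now gives a finitely generated submodule $X'\subset X$ and a half-line with the following property. For each $n$ in the half-line, $(L_{\mathbb K})_{[-c,c]}$ has a basis of brackets $[x_i,y_i]$, where $x_i\in X'$ and $y_i\in\mathbb L_a$ have offsets within $c_1$ of $n$ and $-n$.

For $v\in X'_n$ we have $[[x_i,y_i],v]=[x_i,[y_i,v]]$. Since $X$ has no invariants, the map $v\mapsto([y_i,v])_i$ is injective. Its target has dimension bounded independently of $n$. So $X'$ has bounded components on the half-line, and infinitely many of them are nonzero.

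There is a field isomorphism $\mathbb K\cong\mathbb C$ fixing the countably many structure constants of $L$. So Proposition 5.1 applies. By Lemma 5.2, $L$ maps densely to a simple linearly compact algebra $S$. Let $\Phi$ be the continuous dual of $S$. It is a simple $L$-module of at most countable dimension, hence absolutely simple.

By transfer, we obtain a homomorphism ${}^*L\to S_{\mathbb K}:=\operatorname{Hom}(\Phi,\mathbb K)$. The images of $M_{\pm\beta}$ are nonzero, because $[M_\beta,M_{-\beta}]=L_{\mathbb K}$. They are $L$-submodules, so they are dense. As $S$ is perfect, $[\mathcal L_r,\mathcal L_{-r}]$ has dense image for every $r$. This contradicts $\mathbb L_{-a-1}=0$.

**Step 2. Producing real roots.** Let $\beta$ be remote. Let $\alpha=0$, or let $\alpha\in{}^*R$ with $\deg\alpha/\deg\beta$ infinite. Let $X$ and $Y$ be the $\mathcal L(\beta)$-modules generated by $M_\alpha$ and $M_{-\alpha}$, graded by level. We apply Lemma 2.2 to the nonzero bracket $X\otimes Y\to Z$.

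Its hypotheses follow from Step 1. A quotient of $X$ or $Y$ with finitely many levels is killed by $\mathcal L_r$ for large $r$, hence by $L$. It is therefore zero, because $M_{\pm\alpha}=[L,M_{\pm\alpha}]$. Every nonzero root-graded submodule of $Z$ contains $\mathbb L$, so it is unbounded in both directions.

Moving the resulting nonzero brackets to level $0$, we find that $[X_r,Y_{-r}]\ne0$ for a set of $r$ with bounded gaps in a half-line. For such $r$ this ideal is all of $L_{\mathbb K}$, so $\alpha+r\beta+Q$ contains a real root. Taking $\alpha=0$ and using Lemma 6.1, we see that *every remote root is rich*.

**Step 3. Boundedness.** Suppose $\dim L_n$ is unbounded as $n\to+\infty$. Take $N_1$ with $\dim{}^*L_{N_1}$ infinite. Let $N\ge N_1$ maximize $n^{-d-1}\dim{}^*L_n$. Then $H=\dim{}^*L_N$ is infinite, and
$$\dim{}^*L_n\le(n/N)^{d+1}H\qquad(n\ge N).\tag{5}$$

By Lemma 2.3, there is a real root $\alpha_0$ with $\deg\alpha_0-N$ finite. Since $\bar R$ is infinite, there is a remote $\beta$ with $|\deg\beta|\le\log H$. By Step 2, infinitely many cosets $\alpha_0+r\beta+Q$ contain real roots. At most one of them contains roots of standard weight.

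So there is a rich $\alpha$ with $|\deg\alpha-N|=O(\log H)$. If $k-N$ is finite, every element of $M_{-\alpha}$ has rank $O((\log H)^d)$ on ${}^*L_k$.

By (F1) and (F4), there is such a $k$ with $\dim{}^*L_k^\times\ge\epsilon_1H$. Take $s=d+4$ and a large $T$, and let $\Sigma$ be given by Lemma 6.2. By (F3), for every nonzero $\lambda\in E$ the form $B_\lambda$ involves infinitely many weights. So there are $\dim E$ standard pairs $(x_i,y_i)$ whose coroots separate $E$ and whose weights lie outside $\Sigma-\Sigma$.

The operators $\operatorname{ad}x_i$ and $\operatorname{ad}y_i$ are jointly injective on ${}^*L^\times_k$. They move weights in $\Sigma$ to weights outside $\Sigma$. Hence, in some degree at finite distance from $N$, the sum $W$ of the root spaces with weights outside $\Sigma$ satisfies
$$\dim W\ge\epsilon_1H/(2\dim E+1).$$
Lemma 6.2 and (5) now give $\epsilon_2T^{d+2}\le(4sT)^{d+1}$, with $\epsilon_2>0$ independent of $T$. This is false for large $T$.

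So the components of $L$ are bounded. Proposition 5.1, with $X=L$, completes the proof of Theorem 4.1. ∎

## 9. Identification

**Proposition 9.1.** *A finitely generated two-sided $L$ is of type (b) or (d).*

*Proof.* By Theorem 4.1 and Lemma 5.2, we may assume that $L$ is simple and dense in an infinite-dimensional simple linearly compact algebra $S$. Let $D$ be the degree derivation of $L$.

**Step 1. $S$ is in the list (1), and $D$ is continuous.** Choose finitely many elements of $L$ spanning $S_{(1)}$ modulo $[S_{(1)},S_{(1)}]$. Their commutators of length less than $k$ span $S_{(1)}/S_{(k)}$. Since $L$ has bounded components, these commutators span a space of dimension $O(k)$. So (Q2) puts $S$ in the list (1).

Embed $L$ in $S[[u]]$ by $z\mapsto e^{uD}z$. Its closure modulo $u^2$ projects onto $S$, and meets $uS$ in $0$ or $uS$. In the first case $D$ extends continuously to $S$.

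In the second case, finitely many elements of $L$ topologically generate $\mathfrak m=S_{(1)}+uS[[u]]$. This is because the closure of $[\mathfrak m,\mathfrak m]$ is open and contains $u^2S[[u]]$. The $k$-th term of the lower central series of $\mathfrak m$ lies in $\prod_ju^jS_{(k-(a+1)j)}$, whose codimension grows faster than linearly. This contradicts the same $O(k)$ bound.

**Step 2. Polynomial structure.** The continuous dual $\Phi$ of $S$ embeds in $\prod L_n^*$, and $B_\chi$ has finite rank for each $\chi\in\Phi$. By Lemma 2.3, $D$ has no eigenvector in $\Phi$. So $D$ is surjective on $S$, and its $\partial_t$-coefficient is nonzero. By (Q2), $\Phi$ is finitely generated over $\mathbb C[D]$. It is therefore free, say of rank $b$.

A basis of $\Phi$ identifies each $S_n=\ker(D-n)$ with $\mathbb C^b$. We have $L_n\subset S_n$. Each $z\in L_j$ acts from $S_n$ to $S_{n+j}$ by a matrix polynomial in $n$.

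The $\partial_t$-coefficient is a nonzero element of $\Phi$, so it is not homogeneous. Hence some even $x\in L_p$ with $p\ne0$ has the same coefficient as $D$. We may assume $p>0$. Then $x-D$ preserves the filtration, so it acts locally finitely on $\Phi$.

Take a finite-dimensional $(x-D)$-stable space generating $\Phi$ over $\mathbb C[D]$, with a stable full flag. This gives a chain of $\langle x,D\rangle$-submodules of $\Phi$ with cyclic quotients $\mathbb C[D]v$, where $xv=(D+\text{const})v$. Consequently the matrix $A(n)$ of $x:S_n\to S_{n+p}$ is invertible for large $|n|$, and is triangular in a basis depending rationally on $n$. Since dimensions are bounded, $[x,L_n]=L_{n+p}$ for large $|n|$.

**Step 3. A rational submodule of the same size.** We construct subspaces $Y_n\subset S_n$, for large $n$, with three properties:

- $\dim Y_n=\dim L_n$;
- for each $j$, $[L_j,Y_n]\subset Y_{n+j}$ for all large $n$;
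- $Y_n$ depends rationally on $n$ in each residue class modulo some $q$.

Take a triangular invertible solution of $G(n+p)=A(n)G(n)$. Then $L_n=G(n)V_n$ for a $p$-periodic sequence of subspaces $V_n$. Consider all $p$-periodic sequences $V'$ for which $Y=GV'$ has the first two properties. They form a nonempty projective variety.

Regard the equation for $G$ as a first-order system of size $pb$. The identity component of its Galois group acts by $G\mapsto Gg$, with $g$ periodic and triangular. So it is connected and solvable. It preserves our variety, because the operators from $L$ have rational entries. Borel's fixed point theorem gives a fixed $V'$. By (Q5), $Y=GV'$ has the third property.

The same construction works for $n\to-\infty$, and we choose one $q$ for both.

**Step 4. Counting.** Let $\mu_q$ be the group of $q$-th roots of unity. For $\eta\in\mu_q$, let $\Phi_\eta$ be the space of sequences $(\eta^n\chi|_{S_n})_n$ with $\chi\in\Phi$. It is a simple module over $L\rtimes\mathbb CD$, namely the twist of $\Phi$ by the automorphism $\eta^D$. The $\eta$ with $\Phi_\eta\cong\Phi$ form a subgroup $\mu_m$.

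The sum $\bigoplus_\eta\Phi_\eta$ consists of all sequences of linear forms on the $S_n$ that are polynomial on each class modulo $q$. Those vanishing on $Y_n$ for large $n$ form a submodule. The quotient has $\mathbb C[D]$-rank $\sum\dim L_n>0$, where the sum is over $q$ consecutive large values of $n$.

This quotient is semisimple. Multiplication by $\eta^n$ shows that it is isomorphic to each of its twists. So it has at least $q/m$ simple summands, each of rank $b$, and
$$\sum\dim L_n\ge qb/m.\tag{6}$$

Let $\zeta$ generate $\mu_m$. The topology of $L$ is defined by the annihilators of finite subsets of $\Phi$. So the isomorphism $\Phi_\zeta\cong\Phi$ shows that $\zeta^D$ is continuous. It extends to an automorphism $\sigma$ of $S$ commuting with $D$, with $\sigma^m=1$.

Thus $L\subset\widetilde L=\widetilde L(S,D,\sigma)$. Decomposing $\Phi$ under $\sigma$ shows that any $q$ consecutive components of $\widetilde L$ have total dimension $qb/m$. By (6) and its analogue at $-\infty$, we have $L_n=\widetilde L_n$ for large $|n|$.

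The finite-dimensional $L$-module $\widetilde L/L$ is trivial, so $L$ is an ideal of $\widetilde L$. It is simple and has zero centralizer, so it is the unique minimal ideal. ∎

## 10. Proof of the Theorem

Let $L$ be any graded-simple Lie superalgebra of finite growth. By Proposition 3.2 we may assume that $R$ is infinite, so $L$ is two-sided. By Proposition 9.1, it suffices to prove that $L$ is finitely generated.

Let $L^{(i)}$ be the subalgebra generated by $L^\times_{[-i,i]}$. By Proposition 3.1 and (F1), these subalgebras exhaust $L$. For large $i$, the subalgebra $L^{(i)}$ contains $\mathfrak h$, so it is perfect and has a graded-simple quotient $\mathfrak s_i$.

For fixed $n$ and large $i$, the space $L_n$ maps isomorphically onto $(\mathfrak s_i)_n$. Indeed, by (F2), a nonzero homogeneous element of $L_n$ in the kernel would generate $\mathfrak h$, and hence all of $L^{(i)}$. So the number of real roots of $\mathfrak s_i$ tends to infinity, while the dimension of the span of its weights stays bounded. By Proposition 3.2, $\mathfrak s_i$ has infinitely many real roots for large $i$. By Proposition 9.1, it is then of type (b) or (d).

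*For algebras of types (b) and (d), all components are bounded in terms of the degree-zero component.* To see this, attach a semisimple Lie algebra $\mathfrak r$ to the algebra.

- In type (b), let $\mathfrak r$ be the semisimple quotient of the even part of the underlying finite-dimensional algebra.
- In type (d), the rank $b$ is bounded in terms of $\ell$, so we may assume $\ell$ is large. Then $S_{\bar0}$ has a characteristic subquotient $\mathfrak r[[t]]$, with $\mathfrak r=\mathfrak{sl}_\ell$ or $\mathfrak{so}_\ell$, on which $D$ is conjugate to $\partial_t$.

By Kac's lists, $\mathfrak r$ has at most three simple factors, and the dimensions of all components are bounded in terms of $\operatorname{rk}\mathfrak r$. In both types the even part has a twisted loop algebra of $\mathfrak r$ as a graded subquotient. For (d), this uses the fact that such a loop algebra is generated by its components of large positive and negative degree. The degree-zero part $\mathfrak r^\sigma$ has dimension at least $\operatorname{rk}\mathfrak r/6$. This proves the claim.

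Applying the claim to the $\mathfrak s_i$ shows that $\dim L_n$ is bounded.

Finally, fix a large $i_0$, and suppose $L^{(j)}\ne L^{(i)}$ with $j>i\ge i_0$. The quotient $L^{(j)}/L^{(i)}$ has a nonzero weight $\mu$, in some degree $k$. Apply Lemma 2.3 to $\mathfrak s_{i_0}$. For each large $n$, it gives a pair in $L^{(i_0)}$, of degree within a fixed distance of $n$, whose coroot is not killed by $\mu$. So the quotient is nonzero within that distance of $k+n$ or of $k-n$.

The degrees occurring in the quotient therefore have lower density at least some $\epsilon>0$, independent of $i$ and $j$. Since $\dim L_n$ is bounded, the chain $L^{(i)}$ has only finitely many strict inclusions. Hence $L$ is finitely generated. ∎
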